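\documentclass[11pt,reqno,letterpaper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\biRic}{biRic}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\RCD}{RCD}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
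\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}

\title[Intermediate curvature and volume growth]
{Sharp asymptotic volume estimates under\\ positive intermediate curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C21; Secondary 53C23, 58J35}
\keywords{Intermediate curvature, scalar curvature, volume growth,
heat kernel entropy, Stam inequality}

\begin{document}

\begin{abstract}
Consider a complete noncompact $n$-manifold with $\Ric\geq0$ whose
$(k+1)$-intermediate curvature, $1\leq k\leq n-2$, is at least $n-k-1$
up to an integrable error. We show that its volume grows no faster than
that of $\R^k\times\Sph^{n-k}$:
$$
 \limsup_{R\to\infty}\frac{\Vol B_R(p)}{R^k}\leq v_k\,\omega_{n-k},
$$
where $v_k$ and $\omega_{n-k}$ are the volumes of the unit $k$-ball and
the unit $(n-k)$-sphere. The case $k=n-2$ gives the sharp asymptotic
constant in Gromov's volume growth problem for scalar curvature in every
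dimension. From the case $k=1$ we recover the sharp bi-Ricci estimates
of J.~Zhu under a weaker hypothesis. The proof rests on a sharp bound
for the entropy of the heat kernel and on a monotonicity formula that
comes from a Riemannian form of Stam's inequality.
\end{abstract}

\maketitle

\section{Introduction}

A problem of Gromov \cite[Section~2.A(b)]{Gromov} asks for the bound
$$
 \Vol B_R(p)\leq C(n)R^{n-2}
$$
on complete noncompact $n$-manifolds with $\Ric\geq0$ and $\Scal\geq2$.
For $n=3$ the bound is due to Munteanu and Wang \cite{MW}, and the
optimal constant as $R\to\infty$ to Wei, Xu, and Zhang \cite{WXZ}.
Proofs for arbitrary $n$ appeared in 2026 in work of Ge \cite{Ge}, of
Kong and Zhu \cite{KZ}, and of Antonelli \cite{Antonelli}. Qin
\cite{Qin} allows the scalar curvature bound to fail on a set of finite
volume. As far as we know, the optimal constant has not been found for
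any $n\geq4$, even asymptotically; compare
\cite[Section~4]{Antonelli} and \cite[Section~1]{Zhu}.

The problem belongs to a family indexed by the intermediate curvatures
of Brendle, Hirsch, and Johne \cite{BHJ}. For a $(k+1)$-plane
$W\subset T_xM$ with orthonormal basis $e_0,\dots,e_k$, put
$$
 \cC_{k+1}(W)=\sum_a\Ric(e_a,e_a)-\sum_{a<b}\Rm(e_a,e_b,e_b,e_a),
$$
and let $\cC_{k+1}(x)$ be the minimum over all such $W$. Thus $\cC_2$ is
the bi-Ricci curvature and $\cC_{n-1}=\Scal/2$. Let $v_k$ be the volume
of the unit ball in $\R^k$ and $\omega_m$ that of the unit sphere
$\Sph^m$. The model space $\R^k\times\Sph^{n-k}$ has
$$
 \cC_{k+1}=n-k-1\quad\text{and}\quad\Vol B_R\sim v_k\omega_{n-k}R^k.
$$
When $\Ric\geq0$ and $\cC_{k+1}\geq n-k-1$ everywhere, Antonelli
\cite{Antonelli} and Koirala \cite{Koirala} proved
$\Vol B_R(p)\leq C(n)R^k$ with an unspecified constant.

Sharp constants are known for $k=1$. After work in low dimensions by
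Antonelli and Xu \cite{AX} and by Zhou and Zhu \cite{ZhouZhu}, J.~Zhu
\cite{Zhu} showed for all $n\geq3$ that, if $M$ is noncompact,
$\Ric\geq0$, and $\biRic\geq n-2$ off a compact set, then
\begin{equation}\label{eq:zhu}
 \sup_{R>0}\frac{\Vol B_R(p)}R\leq2\omega_{n-1}
 \quad\text{and}\quad
 \lim_{R\to\infty}\frac{\Vol B_R(p)}R\leq e(M)\omega_{n-1},
\end{equation}
where $e(M)$ counts the ends. That proof uses separating hypersurfaces
and is therefore tied to linear growth. It leaves the following question.

\begin{question}\label{ques}
Let $2\leq k\leq n-2$. If $\Ric\geq0$, and $\cC_{k+1}\geq n-k-1$ off a
compact set, is the volume growth at most that of
$\R^k\times\Sph^{n-k}$? Which parts of \eqref{eq:zhu} survive?
\end{question}

Our main result gives the sharp constant for every $k$.

\begin{theorem}\label{thm:main}
Let $1\leq k\leq n-2$, and let $p$ be a point of a connected, complete,
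noncompact Riemannian $n$-manifold $M$. Assume that, for some
$\Lambda<\infty$,
\begin{equation}\label{eq:hyp}
 \Ric\geq0\quad\text{and}\quad
 \int_M(n-k-1-\cC_{k+1})_+\leq\Lambda\Vol B_1(p).
\end{equation}
Then
\begin{equation}\label{eq:sharp}
 \Theta^k:=\limsup_{R\to\infty}\frac{\Vol B_R(p)}{R^k}
 \leq v_k\,\omega_{n-k}.
\end{equation}
More precisely, the following statements hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $\eps>0$, the inequality
$$
 \Vol B_R(p)\leq(1+\eps)\,v_k\,\omega_{n-k}R^k
$$
holds for all $R>0$ outside at most $J(n,\Lambda,\eps)$ of the intervals
$[2^j,2^{j+1})$, $j\in\mathbb Z$.
\item If $R_i\to\infty$ and $(M,R_i^{-1}d,p)$ converges to $(X,d_X,o)$
in the pointed Gromov--Hausdorff sense, then
$$
 \limsup_{i\to\infty}\frac{\Vol B_{R_i}(p)}{R_i^k}
 \leq\cH^k(B_1(o))\,\omega_{n-k}.
$$
\item If $\Theta^k>0$, then $\Vol B_{rR}(p)/\Vol B_R(p)\to r^k$ as
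$R\to\infty$, for every $r>0$.
\end{enumerate}
\end{theorem}

The integral in \eqref{eq:hyp} is finite under the assumptions of
Question~\ref{ques}. The model space gives equality in \eqref{eq:sharp}
and in (ii), and its quotient by $(x,y)\mapsto(-x,-y)$ gives equality in
(ii). The factor $\cH^k(B_1(o))$ takes over the role of $e(M)$. The two
extreme values of $k$ give the following.

\begin{corollary}\label{cor:scalar}
If $M^n$, $n\geq3$, is connected, complete and noncompact, $\Ric\geq0$,
and $\Scal\geq2$ off a set of finite volume, then
$$
 \limsup_{R\to\infty}\frac{\Vol B_R(p)}{R^{n-2}}\leq4\pi v_{n-2}.
$$
Equality holds on $\R^{n-2}\times\Sph^2$.
\end{corollary}

\begin{corollary}\label{cor:biric}
Under the assumptions of Theorem~\ref{thm:main} with $k=1$, the limit in
\eqref{eq:zhu} exists and both inequalities in \eqref{eq:zhu} hold at
every point.
\end{corollary}

For larger $k$, the exceptional radii in (i) and the upper limit in
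\eqref{eq:sharp} cannot be avoided in general.

\begin{proposition}\label{prop:examples}
There are complete noncompact $n$-manifolds with $\Ric\geq0$ of each of
the following kinds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $2\leq k\leq n-2$: $\cC_{k+1}\geq n-k-1$ off a compact set,
and $\sup_R R^{-k}\Vol B_R(p)$ is as large as we wish.
\item For $k\geq2$ and $n$ large in terms of $k$: $\cC_{k+1}\geq n-k-1$
everywhere, and $\sup_R R^{-k}\Vol B_R(p)>2v_k\omega_{n-k}$.
\item For $3\leq k\leq n-2$: $\cC_{k+1}\geq n-k-1$ everywhere and
$\Theta^k=v_k\omega_{n-k}$, but $R^{-k}\Vol B_R(p)$ has no limit. In
particular, equality in \eqref{eq:sharp} does not characterize the model.
\end{enumerate}
\end{proposition}

Two points are left open. We do not know whether the limit in
\eqref{eq:sharp} always exists for $k=2$. Nor do we decide whether
$\Vol B_R(p)\leq4\pi v_{n-2}R^{n-2}$ at \emph{every} radius when
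$n\geq4$ and $\Scal\geq2$ everywhere. In that case (i) gives the
inequality up to a factor $1+\eps$, outside a number of dyadic intervals
that depends only on $n$ and $\eps$.

The proof starts from the approach of Ge \cite{Ge}, in which the growth
of the entropy of the heat kernel is governed by the trace of the Fisher
metric. A variant of the Hodge obstruction of \cite{Antonelli,KZ} shows
that at large scales this metric has rank at most $k$, up to a summable
error. This accounts for the exponent $k$. Two further steps are needed
for the constant.

First, if the entropy is as large as on the model, then at unit scale
and near a typical point $M$ is close to a product $\R^k\times Y$. We
show that the intermediate curvature bound passes to the limit as the
sharp Bochner inequality on $Y$. Hence $Y$ has volume at most
$\omega_{n-k}$, and the sharp entropy bound follows.

Second, entropy determines volume only up to a dimensional factor, unless
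the heat kernel is nearly Gaussian. With Euclidean volume growth this is
the setting of Ni's entropy formula \cite{Ni}, but our manifolds collapse
at infinity. We adapt the conditional expectation proof of Stam's
inequality \cite{Stam,Blachman} to obtain a monotonicity formula that
compares the entropy at two different scales. It forces the heat kernel
to be close to a $k$-dimensional Gaussian at all but boundedly many of
the relevant scales.

\subsection*{Arrangement of the paper}
Section~\ref{sec:rank} contains the rank estimate and
Section~\ref{sec:entropy} the entropy bound. The monotonicity formula is
the subject of Section~\ref{sec:stam}. The results stated above are
deduced in Section~\ref{sec:main}. Known facts on heat kernels and limit
spaces are stated in Appendix~\ref{sec:appendix}.

\section{Rank of the Fisher metric at large scales}\label{sec:rank}

From now on, manifolds are connected, complete, noncompact and
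$n$-dimensional, with $\Ric\geq0$. We put
$$
 m=n-k\geq2,\qquad\kappa=(m-1-\cC_{k+1})_+,\qquad
 V_t(x)=\Vol B_{\sqrt t}(x).
$$
Unless stated otherwise, $C$ depends only on $n$ and $\Lambda$. Let
$H_t(x,y)$ be the heat kernel and $P_t=e^{t\Delta}$. The bounds
\eqref{eq:gauss} and \eqref{eq:loggrad} justify the differentiations
under the integral sign and the integrations by parts below. Define the
entropy and its $k$-dimensional normalization by
$$
 S_t(x)=-\int_MH_t(x,y)\log H_t(x,y)\,dy,\qquad
 N_t=S_t-\frac k2\log(4\pi et),
$$
and the \emph{Fisher metric} by
$$
 g_t(\xi,\xi)=2t\int_M\langle\nabla_x\log H_t(x,y),\xi\rangle^2
 H_t(x,y)\,dy,\qquad\xi\in T_xM.
$$
The left inequality of \eqref{eq:poincare}, applied to
$y\mapsto\langle\nabla_x\log H_t(x,y),\xi\rangle$, gives $g_t\leq g$.
Denote the eigenvalues of $g_t$ by
$1\geq\lambda_1(x,t)\geq\dots\geq\lambda_n(x,t)\geq0$. Since
$(\partial_t-\Delta)(-H\log H)=|\nabla H|^2/H$, we have
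\begin{equation}\label{eq:heatS}
 (\partial_t-\Delta)S_t=\frac{\tr g_t}{2t}.
\end{equation}

Call a pair $(x,T)\in M\times[1,\infty)$ \emph{$\Lambda$-admissible} if
$$
 \int_M\kappa\leq\Lambda T^{-1/2}V_T(x).
$$
Recall the Calabi--Yau bound $\Vol B_r(p)\geq c(n)r\Vol B_1(p)$ for
$r\geq1$. Together with volume doubling, it shows that under
\eqref{eq:hyp} every pair with $T\geq1$ and $d(p,x)\leq L\sqrt T$ is
$C(n,L)\Lambda$-admissible. The goal of this section is the next estimate.

\begin{proposition}\label{prop:rank}
There is $\alpha=\alpha(n)\in(0,1)$ such that, if $(x,T)$ is
$\Lambda$-admissible and $1\leq s<T$, then
\begin{equation}\label{eq:rank}
 P_{T-s}\bigl(\lambda_{k+1}(\cdot,s)\bigr)(x)
 \leq Cs^{-\alpha}\Bigl(\frac T{T-s}\Bigr)^{1/2}.
\end{equation}
Moreover, for $1\leq t\leq t'\leq T$,
\begin{equation}\label{eq:descent}
 P_{T-t'}N_{t'}(x)
 +\int_t^{t'}P_{T-s}\bigl(1-\lambda_k(\cdot,s)\bigr)(x)\frac{ds}{2s}
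 \leq P_{T-t}N_t(x)+Ct^{-\alpha}.
\end{equation}
\end{proposition}

The curvature enters through an integration by parts, which is a variant
of the Weitzenb\"ock arguments in \cite[Proposition~3.1]{Antonelli} and
\cite[Lemma~4.2]{KZ}. It will matter in Section~\ref{sec:entropy} that
$X_0$ is absent from the first factor on the right.

\begin{lemma}\label{lem:parts}
Let $\phi$ be a compactly supported Lipschitz function, and let
$X_0,\dots,X_k$ be smooth vector fields with $|X_a|\leq L$ on its
support. Let $W$ be their span, $G$ their Gram matrix, and
$(G^{ab})=G^{-1}$. Let $\zeta$ be either $\det^2$ or a smooth function
compactly supported in the positive definite matrices. Then
\begin{multline*}
 \Bigl|\int_{\{\det G>0\}}\phi\,\zeta(G)
 \Bigl(\cC_{k+1}(W)-\sum_{a,b}G^{ab}\Ric(X_a,X_b)\Bigr)\Bigr|\\
 \leq C(n,L,\zeta)\int_M\Bigl(\sum_{a=1}^k|\nabla X_a|\Bigr)
 \Bigl(|\nabla\phi|+|\phi|\sum_{a=0}^k|\nabla X_a|\Bigr).
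\end{multline*}
\end{lemma}

\begin{proof}
The integrand on the left is
$$
 -\frac\phi2\sum\zeta(G)G^{aa'}G^{bb'}\Rm(X_a,X_b,X_{b'},X_{a'}).
$$
The coefficients $\zeta(G)G^{aa'}G^{bb'}$ extend smoothly to all
symmetric matrices. The extended sum vanishes where $\det G=0$; for
$\zeta=\det^2$ this is because $\sum_a(\operatorname{adj}G)^{aa'}X_a=0$
there. So we may integrate over $M$. Terms with $a'=b'$ vanish, and by
antisymmetry each remaining term can be written with $b'\geq1$. Now use
$$
 \Rm(X_a,X_b,X_{b'},X_{a'})
 =\langle\nabla^2_{X_a,X_b}X_{b'}-\nabla^2_{X_b,X_a}X_{b'},X_{a'}\rangle
$$
and integrate the outer derivative by parts. Every resulting term
contains $\nabla X_{b'}$ and one further derivative, which falls on
$\phi$ or on one of the fields.
\end{proof}

We also use the following consequence of Bochner's formula and Young's
inequality, valid for smooth $f$ and compactly supported Lipschitz $\phi$:
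\begin{equation}\label{eq:bochner}
 \int\phi^2\bigl(|\nabla^2f|^2+\Ric(\nabla f,\nabla f)\bigr)
 \leq C\int\bigl(\phi^2(\Delta f)^2+|\nabla\phi|^2|\nabla f|^2\bigr).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:rank}]
Fix a ball $B=B_{\sqrt s}(q)$ and put $V=\Vol B$ and
$\eta_B=s^{-1}+\fint_{2B}\kappa$. Given $y_0,\dots,y_k\in M$, let
$X_a=\sqrt s\,V\,\nabla H_s(\cdot,y_a)$. By \eqref{eq:gauss}, on $3B$
we have
$$
 |X_a|\leq Ce^{-d(\cdot,y_a)^2/5s},\qquad
 |\operatorname{div}X_a|\leq Cs^{-1/2}.
$$
Hence $\fint_{2B}(|\nabla X_a|^2+\Ric(X_a,X_a))\leq C/s$ by
\eqref{eq:bochner}. As $\Ric\geq0$, the terms $|\Ric(X_a,X_b)|$ obey the
same bound. Apply Lemma~\ref{lem:parts} with $\zeta=\det^2$ and a cutoff
between $B$ and $2B$. Since $\cC_{k+1}\geq1-\kappa$, we get
\begin{equation}\label{eq:detG}
 \fint_B(\det G)^2\leq C\eta_B
\end{equation}
uniformly in $y_0,\dots,y_k$.

By the Cauchy--Binet formula, the $(k+1)$-st elementary symmetric
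function of $\lambda_1,\dots,\lambda_n$ at $(z,s)$ equals
$$
 \frac{2^{k+1}}{(k+1)!}\int_{M^{k+1}}\det G(z)
 \prod_{a=0}^k\frac{dy_a}{V^2H_s(z,y_a)}.
$$
Hadamard's inequality gives
$\det G\leq(\det G)^{1/8}\prod_a|X_a|^{7/4}$. Using the lower bound in
\eqref{eq:gauss} and $\frac7{20}-\frac13=\frac1{60}$, we find for $z\in B$
$$
 \lambda_{k+1}(z,s)^{k+1}\leq C\int_{M^{k+1}}(\det G(z))^{1/8}
 \prod_{a=0}^k\frac{e^{-d(q,y_a)^2/120s}}V\,dy_a.
$$
The product measure has mass at most $C$. So \eqref{eq:detG} and
H\"older's inequality give
$\fint_B\lambda_{k+1}(\cdot,s)\leq C\eta_B^\gamma$, where
$\gamma=\frac1{16(k+1)}$.

For $r\geq\sqrt T$, cover $B_r(x)$ by such balls $B$, centered in
$B_r(x)$, whose doubles have bounded overlap. By H\"older's inequality
and admissibility,
$$
 \fint_{B_r(x)}\lambda_{k+1}(\cdot,s)
 \leq C\bigl(s^{-1}+\Lambda T^{-1/2}\bigr)^\gamma\leq Cs^{-\gamma/2}.
$$
Moreover,
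$H_{T-s}(x,\cdot)\leq C(\frac T{T-s})^{n/2}V_T(x)^{-1}e^{-d(x,\cdot)^2/5T}$.
Summing over dyadic annuli bounds the left side of \eqref{eq:rank} by
$Cs^{-\gamma/2}(\frac T{T-s})^{n/2}$. That side lies in $[0,1]$, so it
is at most its own $n$-th root. This proves \eqref{eq:rank}.

Finally, \eqref{eq:heatS} gives
$\frac d{ds}P_{T-s}N_s=\frac1{2s}P_{T-s}(\tr g_s-k)$, and
$$
 \tr g_s-k\leq-(1-\lambda_k)+n\lambda_{k+1}.
$$
Integrating in $s$ and using \eqref{eq:rank} proves \eqref{eq:descent}.
\end{proof}

\section{A sharp entropy comparison theorem}\label{sec:entropy}

On $\R^k\times\Sph^m$ we have $N_T\to\log\omega_m$ as $T\to\infty$. We
now show that this value is extremal.

\begin{theorem}\label{thm:entropy}
For every $\eps>0$ there is $T_0=T_0(n,\Lambda,\eps)$ such that
$$
 N_T(x)\leq\log\omega_m+\eps
$$
for every $\Lambda$-admissible pair $(x,T)$ with $T\geq T_0$.
\end{theorem}

We first construct splitting functions from eigenvalues close to one.
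The argument parallels \cite[Proposition~3.2]{KZ}, where a different
heat kernel metric is used.

\begin{lemma}\label{lem:splitting}
Let $y_i\in M_i$ and $t_i\to\infty$ satisfy $\lambda_k(y_i,t_i)\to1$.
Then there are smooth functions $u_i^1,\dots,u_i^k$ with
$|\nabla u_i^a|\leq C$ on $B_{\sqrt{t_i}}(y_i)$ and, for all $r,a,b$,
$$
 \fint_{B_r(y_i)}\Bigl(|\nabla^2u_i^a|^2+\Ric(\nabla u_i^a,\nabla u_i^a)
 +|\langle\nabla u_i^a,\nabla u_i^b\rangle-\delta_{ab}|\Bigr)\to0.
$$
\end{lemma}

\begin{proof}
Omit the index $i$. Let $e_1,\dots,e_k\in T_yM$ be orthonormal
eigenvectors for $\lambda_1,\dots,\lambda_k$. For a unit vector $e$ in
their span put
$$
 \psi^e(z)=2t\langle\nabla_y\log H_t(y,z),e\rangle,\qquad
 u_s^e=P_{t-s}\psi^e,\qquad q_e(s)=P_s|\nabla u_s^e|^2(y).
$$
Since $\langle\nabla u_0^e(y),e\rangle=g_t(e,e)$, we have
$q_e(0)\geq\lambda_k^2$. Since $P_t\psi^e(y)=0$, we have
$$
 2\int_0^tq_e(s)\,ds=P_t\bigl((\psi^e)^2\bigr)(y)=2t\,g_t(e,e)\leq2t.
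$$
By Bochner's formula,
$$
 q_e'(s)=2P_s\bigl(|\nabla^2u_s^e|^2
 +\Ric(\nabla u_s^e,\nabla u_s^e)\bigr)(y)\geq0.
$$
Therefore $\lambda_k^2\leq q_e\leq2-\lambda_k^2$ on $[0,t/2]$. Choose
$s=s_i\in[1,2]$ with $\sum_aq_{e_a}'(s)\to0$, and set $u^a=u_s^{e_a}$.
As $u_s^e$ is linear in $e$, we have $q_e'(s)\to0$ and $q_e(s)\to1$
uniformly in $e$. The right inequality of \eqref{eq:poincare}, applied
to $|\nabla u_s^e|$, now gives $P_s((|\nabla u_s^e|-1)^2)(y)\to0$.
Polarization and the lower bound in \eqref{eq:gauss} give the stated
limit. Finally, $|\psi^e|\leq C(\sqrt t+d(y,\cdot))$ by
\eqref{eq:loggrad}, so the gradient bound follows from \eqref{eq:gauss}.
\end{proof}

The next lemma is the source of the sharp constant. For $n=3$, the
passage of the curvature bound to the cross-section was proved by B.~Zhu
and X.~Zhu \cite{ZZ} with Ricci flow. Diameter bounds for the
cross-section in higher dimensions are in \cite{WXZZ,Antonelli}.

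\begin{lemma}\label{lem:section}
In the setting of Lemma~\ref{lem:splitting}, assume also that
$\inf_i\Vol B_1(y_i)>0$ and that $\int_{B_r(y_i)}\kappa\to0$ for every
$r$. Then a subsequence of $(M_i,\Vol,y_i)$ converges to a product
$(\R^k\times Y,\mathcal L^k\otimes\mathfrak m)$, where $Y$ is an
$\RCD(m-1,m)$ space with $\mathfrak m(Y)\leq\omega_m$.
\end{lemma}

\begin{proof}
We use facts (L1)--(L3) of the appendix. Along a subsequence the spaces
converge, and the functions $u_i^a-u_i^a(y_i)$ converge to harmonic
functions with orthonormal gradients. So the limit is $\R^k\times Y$,
these functions are the coordinates of $\R^k$, and $Y$ is $\RCD(0,m)$.
Balls of radius $r$ in the limit have measure at most $v_nr^n$; in
particular $Y$ is not a point.

Let $f$ and $\varphi\geq0$ be compactly supported Lipschitz functions on
$Y$. Fix $s>0$, put $h=P_s^Yf$, and regard $f$ and $h$ as functions on
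$\R^k\times Y$. Take uniformly bounded functions $f_i$ on $M_i$
converging locally uniformly to $f$, and put $h_i=P_sf_i$. By
\eqref{eq:gauss}, the functions $h_i$, $\Delta h_i$, $\Delta^2h_i$ are
uniformly bounded and uniformly Lipschitz. Thus $h_i\to h$ and
$\Delta h_i\to\Delta h$, locally uniformly and strongly in
$W^{1,2}_{\rm loc}$. By \eqref{eq:bochner}, the functions
$|\nabla^2h_i|^2$ and $\Ric(\nabla h_i,\nabla h_i)$ are bounded in
$L^1_{\rm loc}$. Hence $|\nabla h_i|^2\to|\nabla h|^2$ weakly in
$W^{1,2}_{\rm loc}$. The Gram matrix $G$ of
$$
 X_0=\nabla h_i,\qquad X_a=\nabla u_i^a\quad(1\leq a\leq k)
$$
is locally bounded and converges strongly in $L^2_{\rm loc}$ to
$\operatorname{diag}(|\nabla h|^2,1,\dots,1)$.

Let $\phi$ be the product of $\varphi$ with a nonnegative function in
$C_c^\infty(\R^k)$ of integral one. Choose uniformly Lipschitz functions
$\phi_i\geq0$, with uniformly bounded supports, converging to $\phi$
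strongly in $W^{1,2}$. Bochner's formula reads
\begin{multline}\label{eq:weakbochner}
 -\frac12\int\langle\nabla\phi_i,\nabla|\nabla h_i|^2\rangle
 -\int\phi_i\langle\nabla h_i,\nabla\Delta h_i\rangle\\
 =\int\phi_i\Ric(\nabla h_i,\nabla h_i)+\int\phi_i|\nabla^2h_i|^2.
\end{multline}
The left side converges to the same expression in $\phi$ and $h$. We
estimate the two terms on the right.

Let $0\leq\chi\leq1$ be smooth and compactly supported in the positive
definite matrices. Apply Lemma~\ref{lem:parts} with $\phi_i$ and
$\zeta(G)=\chi(G)/G^{00}$. Its right side tends to zero. So do the
integrals involving $\Ric(X_a,X_b)$ with $(a,b)\neq(0,0)$, by the
Cauchy--Schwarz inequality for the nonnegative form $\Ric$. Since
$\cC_{k+1}\geq m-1-\kappa$, we obtain
$$
 \int\phi_i\chi(G)\Ric(\nabla h_i,\nabla h_i)
 \geq(m-1)\int\phi_i\frac{\chi(G)}{G^{00}}-o(1).
$$
Letting $i\to\infty$ and then $\chi\uparrow1$ gives
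\begin{equation}\label{eq:ricterm}
 \liminf_{i\to\infty}\int\phi_i\Ric(\nabla h_i,\nabla h_i)
 \geq(m-1)\int\phi|\nabla h|^2.
\end{equation}

Next put $\Pi_i=g-\sum_adu_i^a\otimes du_i^a$ and $\rho_i=\Delta h_i/m$.
Then $|\Pi_i|^2\to m$ in $L^1_{\rm loc}$, and expanding
$|\nabla^2h_i-\rho_i\Pi_i|^2\geq0$ gives
$$
 |\nabla^2h_i|^2\geq2\rho_i\Delta h_i-\rho_i^2|\Pi_i|^2
 -2\rho_i\sum_{a=1}^k\nabla^2h_i(X_a,X_a).
$$
For $a\geq1$, integration by parts shows that
$$
 \int\phi_i\rho_i\nabla^2h_i(X_a,X_a)
 =-\int G_{0a}\operatorname{div}(\phi_i\rho_iX_a)
 -\int\phi_i\rho_i\nabla^2u_i^a(X_0,X_a)\to0.
$$
Thus $\liminf\int\phi_i|\nabla^2h_i|^2\geq\frac1m\int\phi(\Delta h)^2$.
Combine this with \eqref{eq:weakbochner} and \eqref{eq:ricterm}, and
integrate out $\R^k$. The result is
$$
 -\frac12\int_Y\langle\nabla\varphi,\nabla|\nabla h|^2\rangle
 \geq\int_Y\varphi\Bigl(\langle\nabla h,\nabla\Delta h\rangle
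 +\frac{(\Delta h)^2}m+(m-1)|\nabla h|^2\Bigr).
$$
Since $Y$ is $\RCD(0,m)$, we have $|\nabla h|^2\in W^{1,2}(Y)$. So the
inequality extends to all bounded nonnegative $\varphi\in W^{1,2}(Y)$.
If also $\varphi\in D(\Delta)$ and $\Delta\varphi$ is bounded, the left
side is $\frac12\int\Delta\varphi\,|\nabla h|^2$. In this form it
extends, by density of the functions $P_s^Yf$, to all $h\in D(\Delta)$
with $\Delta h\in W^{1,2}(Y)$. By (L3), $Y$ is $\RCD(m-1,m)$.

Fix $y\in Y$. The Bishop--Gromov inequality in (L3) gives, as
$r\downarrow0$,
$$
 v_nr^n\geq\int_{\{x\in\R^k:|x|<r\}}
 \mathfrak m\bigl(B_{\sqrt{r^2-|x|^2}}(y)\bigr)\,dx
 \geq(1-o(1))\frac{\mathfrak m(Y)}{\omega_m}v_nr^n.
$$
Hence $\mathfrak m(Y)\leq\omega_m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
If the theorem fails, there are $\eps>0$, manifolds $M_i$, and
$\Lambda$-admissible pairs $(x_i,T_i)$ with $T_i\to\infty$ and
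$N_{T_i}(x_i)\geq\log\omega_m+3\eps$. Fix $t\geq1$ so that the error
$Ct^{-\alpha}$ in \eqref{eq:descent} is at most $\eps$. By
\eqref{eq:Svol} and Bishop's inequality, $N_t\leq C(n,t)$ everywhere. We
draw two conclusions from \eqref{eq:descent} with $t'=T_i$.

First, $P_{T_i-t}N_t(x_i)\geq\log\omega_m+2\eps$. So the set
$$
 E_i=\{N_t\geq\log\omega_m+\eps\}
$$
has measure bounded away from zero with respect to
$H_{T_i-t}(x_i,y)\,dy$. By \eqref{eq:gauss}, there are $L\geq1$ and
$c>0$, independent of $i$, such that the balls
$B_i=B_{L\sqrt{T_i}}(x_i)$ satisfy $\Vol(E_i\cap B_i)\geq c\Vol B_i$.

Second, the integral in \eqref{eq:descent} stays bounded. So there are
$t_i\in[\sqrt{T_i},T_i/2]$ with
$P_{T_i-t_i}(1-\lambda_k(\cdot,t_i))(x_i)\to0$. By \eqref{eq:gauss},
$$
 \fint_{B_i}\bigl(1-\lambda_k(\cdot,t_i)\bigr)\to0.
$$

In addition, Fubini's theorem and admissibility give, for each $r$,
$$
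 \fint_{B_i}\Bigl(\int_{B_r(y)}\kappa\Bigr)dy
 \leq v_nr^n\Lambda T_i^{-1/2}\to0.
$$
By Markov's inequality and a diagonal argument, we can choose
$y_i\in E_i$ with $\lambda_k(y_i,t_i)\to1$ and
$\int_{B_r(y_i)}\kappa\to0$ for all $r$. Since $y_i\in E_i$,
\eqref{eq:Svol} and doubling bound $\Vol B_1(y_i)$ from below. Thus
Lemma~\ref{lem:section} applies. The heat kernel of $\R^k\times Y$ is a
product. So, by (L1), $N_t(y_i)$ converges along a subsequence to the
entropy of a probability density on $Y$. By Jensen's inequality this
entropy is at most $\log\mathfrak m(Y)\leq\log\omega_m$, which
contradicts $y_i\in E_i$.
\end{proof}

\section{A Stam inequality and Gaussian scales}\label{sec:stam}

In this section $(M,p)$ satisfies \eqref{eq:hyp}. We abbreviate
$$
 \nu_t=H_t(p,\cdot),\qquad S(t)=S_t(p),\qquad N(t)=N_t(p),
$$
and put
$$
 I(t)=S'(t)=\int|\nabla\log\nu_t|^2\nu_t,\qquad
 w(t)=tN'(t)=tI(t)-\frac k2.
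$$
By \eqref{eq:Svol}, $|w|+t|w'|\leq C$. For $a,b>0$ and $T=a+b$, define
\begin{gather*}
 F(a,b)=P_aS_b(p),\qquad\delta(a,b)=k-P_a(\tr g_b)(p),\\
 \cE(a,b)=a^2I(a)+b^2F_b+2abF_a-T^2I(T),
\end{gather*}
where $F_a$ and $F_b$ are the partial derivatives. By \eqref{eq:heatS},
\begin{equation}\label{eq:Fb}
 F_b-F_a=\frac{k-\delta}{2b}.
\end{equation}
We shall see that $\cE\geq0$. For $a\geq1$ we measure the failure of
$\nu_a$ to be a $k$-dimensional Gaussian by
$$
 D(a)=\frac{\cE(a,b)}b+|\delta(a,b)|,\qquad b=a^{1/4}.
$$

\begin{proposition}\label{prop:gaussian}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item For $1\leq a_0\leq a_1$ we have
$$
 \int_{a_0}^{a_1}D(a)\frac{da}a\leq C-4N(a_0)-4N(a_1).
$$
\item Let $(M_i,p_i)$ satisfy \eqref{eq:hyp} with the same $n,k,\Lambda$.
Suppose that $t_i\to\infty$ and that, on $M_i$,
$\int_{t_i/L}^{Lt_i}D(a)\,da/a\to0$ for every $L>1$. Then for every $r>0$,
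$$
 \Vol B_{r\sqrt{t_i}}(p_i)=(1+o(1))\,e^{N(t_i)}v_k\,(r\sqrt{t_i})^k.
$$
\end{enumerate}
\end{proposition}

In Euclidean space, Stam's inequality is proved by writing the
logarithmic gradient of a convolution as a conditional expectation in two
ways \cite{Stam,Blachman}. On $M$ the two expressions are correlated, but
their correlation can be computed exactly.

Let $\E$ denote expectation for the probability measure
$\nu_a(x)H_b(x,y)\,dx\,dy$ on $M\times M$. Its second marginal is
$\nu_T(y)\,dy$. By \eqref{eq:hodge}, the kernel of the Hodge heat
semigroup $\vec P_b$ has the form $H_b(x,y)Q(x,y)$, where
$Q(x,y):T_xM\to T_yM$ has norm at most one. Define vectors in $T_yM$ by
\begin{gather*}
 A=Q(x,y)\nabla\log\nu_a(x),\qquad B=\nabla_y\log H_b(x,y),\\
 \Xi=aA+bB-T\,\nabla\log\nu_T(y).
\end{gather*}

\begin{lemma}\label{lem:stam}
We have $\E[\Xi\mid y]=0$, $\E|A|^2\leq I(a)$, and
\begin{equation}\label{eq:stam}
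 \cE=\E|\Xi|^2+a^2\bigl(I(a)-\E|A|^2\bigr).
\end{equation}
Moreover $|F_a|\leq n/(2\sqrt{ab})$, and for $b\leq a$,
\begin{equation}\label{eq:balance}
 |w(a)-aF_a|\leq C\sqrt{\cE/b}+\cE/b+|\delta|.
\end{equation}
\end{lemma}

\begin{proof}
Since $\vec P_b\nabla\nu_a=\nabla\nu_T$, we have
$$
 \E[A\mid y]=\E[B\mid y]=\nabla\log\nu_T(y).
$$
Clearly $\E|A|^2\leq I(a)\leq n/2a$ and $\E|B|^2=F_b\leq n/2b$. For the
mixed term put $\varphi_x=\log H_b(x,\cdot)$. By \eqref{eq:hodge} and
$\int\nabla_xH_b(x,y)\,dy=0$,
$$
 (\vec P_b\nabla\varphi_x)(x)
 =\int\nabla_xH_b(x,y)\log H_b(x,y)\,dy=-\nabla S_b(x).
$$
The symmetry of $\vec P_b$ therefore gives
$$
 \E\langle A,B\rangle
 =\int\bigl\langle\nabla\nu_a(x),(\vec P_b\nabla\varphi_x)(x)\bigr\rangle dx
 =-\int\langle\nabla\nu_a,\nabla S_b\rangle=F_a.
$$
This bounds $|F_a|$. It also proves \eqref{eq:stam}, because
$\E|\Xi|^2=\E|aA+bB|^2-T^2I(T)$. Finally, $\E[A-B\mid y]=0$ and
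\eqref{eq:Fb} give
\begin{align*}
 \E\langle\Xi,A-B\rangle&=a\E|A|^2+(b-a)F_a-bF_b\\
 &=w(a)-aF_a+\frac\delta2-a\bigl(I(a)-\E|A|^2\bigr).
\end{align*}
As $\E|A-B|^2\leq2n/b$ for $b\leq a$, \eqref{eq:balance} follows from
\eqref{eq:stam} and the Cauchy--Schwarz inequality.
\end{proof}

On $\R^k$, the function
$$
 z_t=-\log\nu_t-S(t)+\frac k2
$$
equals $d(p,\cdot)^2/4t$ and solves $t|\nabla z_t|^2=z_t$. In general,
$\cE$ and $w$ control the error in this equation.

\begin{lemma}\label{lem:eikonal}
For $b\leq a$ and $T=a+b$,
$$
 \int\bigl|T|\nabla z_T|^2-z_T\bigr|\,\nu_T
 \leq C\sqrt{\cE/b}+\frac{Cb}a+|w(T)|.
$$
\end{lemma}

\begin{proof}
Put $\ell=\log\nu_a$ and $\Psi=P_b(\nu_a\ell)$. Since
$\ell\nabla\nu_a=\nabla(\nu_a\ell-\nu_a)$, we have
$$
 \E[\ell(x)A\mid y]=\frac{\nabla\Psi-\nabla\nu_T}{\nu_T},\quad
 \E[\ell(x)B\mid y]=\frac{\nabla\Psi}{\nu_T},\quad
 \E[\ell(x)\mid y]=\frac\Psi{\nu_T}.
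$$
Together with $\E[\Xi\mid y]=0$, this gives
$$
 \E[(\ell(x)-\ell(y))\,\Xi\mid y]=b\,\nabla U(y),\qquad
 U=\frac Tb\Bigl(\frac\Psi{\nu_T}-\log\nu_T\Bigr)+\log\nu_T.
$$
Integrating \eqref{eq:loggrad} along a minimizing geodesic, we get
$$
 |\ell(x)-\ell(y)|\leq C\frac{d(x,y)}{\sqrt a}
 \Bigl(1+\frac{d(p,x)+d(x,y)}{\sqrt a}\Bigr).
$$
Hence $\E|\ell(x)-\ell(y)|^2\leq Cb/a$, and
$\int|\nabla U|\,\nu_T\leq C\sqrt{\cE/(ab)}$ by \eqref{eq:stam}. By
\eqref{eq:cheeger}, the $L^1(\nu_T)$-distance from $U$ to its mean is at
most $C\sqrt{\cE/b}$.

Differentiating $P_{T-s}(\nu_s\log\nu_s)$ in $s$ shows that
$$
 \Psi-\nu_T\log\nu_T
 =\int_a^TP_{T-s}\Bigl(\frac{|\nabla\nu_s|^2}{\nu_s}\Bigr)ds.
$$
The integrand is at least $|\nabla\nu_T|^2/\nu_T$, by
$|\nabla\nu_T|\leq P_{T-s}|\nabla\nu_s|$ and the Cauchy--Schwarz
inequality. So the function $U_0=T|\nabla\log\nu_T|^2+\log\nu_T$
satisfies $U\geq U_0$ and
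$$
 \int(U-U_0)\,\nu_T=\frac Tb\int_a^T(I(s)-I(T))\,ds\leq\frac{Cb}a.
$$
It remains to note that $T|\nabla z_T|^2-z_T$ differs from $U_0$ by a
constant and has mean $w(T)$.
\end{proof}

Along the curve $b=a^{1/4}$, the inequality $\cE\geq0$ becomes a
monotonicity formula.

\begin{lemma}\label{lem:monotone}
For $a\geq1$ and $b=a^{1/4}$, put
$$
 \Phi(a)=P_aN_b(p),\qquad\bar w(a)=\frac1b\int_a^{a+b}w(s)\,ds,\qquad
 \cW=2\Phi-N-\bar w.
$$
Then, with implied constants depending only on $n$,
\begin{equation}\label{eq:monotone}
 a\Phi'=aF_a-\frac\delta8+O(a^{-3/8}),\qquad
 a\cW'=\frac\cE b+\frac\delta4+O(a^{-3/8}).
\end{equation}
\end{lemma}

\begin{proof}
We have $db/da=b/4a$ and $b|F_a|\leq C\sqrt{b/a}=Ca^{-3/8}$. By
\eqref{eq:Fb},
$$
 a\Phi'=aF_a+\frac b4\Bigl(F_b-\frac k{2b}\Bigr)
 =aF_a+\frac b4F_a-\frac\delta8,
$$
which is the first formula. Next, \eqref{eq:Fb} and
$t^2I(t)=tw(t)+kt/2$ give
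$$
 \frac\cE b=-a\frac{w(T)-w(a)}b-w(T)-\frac\delta2+(2a+b)F_a,
$$
while
$$
 a\bar w'=a\frac{w(T)-w(a)}b+\frac{w(T)-\bar w}4.
$$
The numbers $w(T)$, $\bar w(a)$ and $w(a)=aN'(a)$ agree up to $O(b/a)$.
Substituting, we get $\cE/b=a\cW'-\delta/4+O(a^{-3/8})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gaussian}]
Since $\tr g_b\leq k+n\lambda_{k+1}$, \eqref{eq:rank} gives
$\delta\geq-Ca^{-\alpha/4}$. So \eqref{eq:monotone} implies
$$
 D\leq4a\cW'+Ca^{-\alpha/4}.
$$
Apply \eqref{eq:descent} at $(p,a+b)$, with $(t,t')=(b,a+b)$ and with
$(t,t')=(1,b)$. As $N_1\leq C$ and $|w|\leq C$, we obtain
$N(a)-C\leq\Phi(a)\leq C$. Hence $N-C\leq\cW\leq C-N$, and (i) follows
by integration.

For (ii) we use the variable $\tau=\log(t/t_i)$, write a dot for
$d/d\tau$, and mostly omit the index $i$. Call a sequence of functions
of $\tau$ \emph{negligible} if it tends to zero in $L^1_{\rm loc}(\R)$.
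We need one elementary fact:
\begin{itemize}
\item[$(*)$] if $j>0$, the $y_i$ are uniformly bounded, and
$\dot y_i-jy_i$ is negligible, then $y_i\to0$ locally uniformly.
\end{itemize}
To see this, let $i\to\infty$ and then $L\to\infty$ in
$$
 y_i(\tau)=e^{-jL}y_i(\tau+L)
 -\int_0^Le^{-j\sigma}(\dot y_i-jy_i)(\tau+\sigma)\,d\sigma.
$$

\medskip\noindent\textbf{Step 1.} \emph{The entropy grows at the
$k$-dimensional rate.}
By assumption, $D$ and hence $\sqrt D$ are negligible. By
\eqref{eq:balance} and \eqref{eq:monotone}, so are $\dot N-\dot\Phi$ and
$\dot\cW$. Therefore
$$
 w-\dot{\bar w}=\dot\cW+2(\dot N-\dot\Phi)
$$
is negligible. Since $w-\bar w\to0$, $(*)$ shows that $w\to0$ locally
uniformly. By Lemma~\ref{lem:eikonal}, the function
$$
 \epsilon(t)=\int\bigl|t|\nabla z_t|^2-z_t\bigr|\,\nu_t
$$
is negligible as well.

\medskip\noindent\textbf{Step 2.} \emph{The distribution of $z_t$.}
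Write $d_p=d(p,\cdot)$. By \eqref{eq:gauss}--\eqref{eq:Svol},
\begin{equation}\label{eq:zbounds}
 \frac{d_p^2}{5t}-C\leq z_t\leq\frac{d_p^2}{3t}+C,\qquad
 t|\nabla z_t|^2\leq C\Bigl(1+\frac{d_p^2}t\Bigr).
\end{equation}
So each moment $\mu_j=\int z_t^j\nu_t$ is uniformly bounded. The heat
equation and an integration by parts give, for $j\geq1$,
\begin{align*}
 \dot\mu_j&=\int\bigl(jz_t^{j-1}-j(j-1)z_t^{j-2}\bigr)\,
 t|\nabla z_t|^2\,\nu_t-j\,tI(t)\,\mu_{j-1}\\
 &=j\mu_j-j\Bigl(j-1+\frac k2\Bigr)\mu_{j-1}
 +O_j\bigl(\sqrt\epsilon+|w|\bigr).
\end{align*}
In the second line we used \eqref{eq:zbounds} and the Cauchy--Schwarz
inequality. By $(*)$ and induction on $j$,
$$
 \mu_j\to\frac k2\Bigl(\frac k2+1\Bigr)\cdots\Bigl(\frac k2+j-1\Bigr)
$$
locally uniformly in $\tau$. These are the moments of the law
$\Gamma(k/2)^{-1}z^{k/2-1}e^{-z}\,dz$ on $(0,\infty)$, and they determine
it. So the law of $z_t$ under $\nu_t$ converges to it whenever $\tau$
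stays bounded. Since $z_t\geq-C$, it follows that
$\int e^{-z_t}\nu_t\to2^{-k/2}$. The identity
$\nu_t(p)=\int\nu_{t/2}^2$ and Step~1 now give
\begin{equation}\label{eq:center}
 z_t(p)=S(t/2)-S(t)-\log\int e^{-z_{t/2}}\nu_{t/2}\to0.
\end{equation}
Also $e^{z_t}\nu_t=e^{-N(t)}(4\pi t)^{-k/2}$ is constant on $M$.
Integrating it over a sublevel set gives, for each $r>0$,
\begin{equation}\label{eq:sublevel}
 \frac{\Vol\{z_t\leq r^2/4\}}{e^{N(t)}t^{k/2}}
 \to\frac{(4\pi)^{k/2}}{\Gamma(k/2)}\int_0^{r^2/4}z^{k/2-1}dz=v_kr^k.
\end{equation}

\medskip\noindent\textbf{Step 3.} \emph{The sublevel sets are almost balls.}
Choose $t=t_i'$ with $t_i'/t_i\to1$ and $\epsilon(t_i')\to0$. Fix $L>1$
and $0<\eta<1$, and put $h=2\sqrt{t((z_t)_++\eta)}$. Then
$$
 |\nabla h|^2\leq1+\eta^{-1}\bigl|t|\nabla z_t|^2-z_t\bigr|,
$$
so the mean of $(|\nabla h|-1)_+$ on $B_{4L\sqrt t}(p)$ tends to zero.
Let $y\in B_{L\sqrt t}(p)$. The segment inequality
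\cite[Theorem~2.11]{CC} gives $p'\in B_{\eta\sqrt t}(p)$ and
$y'\in B_{\eta\sqrt t}(y)$ with
$$
 h(y')\leq h(p')+d(p',y')+o(\sqrt t),
$$
uniformly in $y$. By \eqref{eq:zbounds}, the values of $z_t$ at $p',y'$
differ from those at $p,y$ by at most $CL\eta$. Using \eqref{eq:center}
and letting $\eta\downarrow0$, we conclude that
\begin{equation}\label{eq:zupper}
 z_t\leq\frac{d_p^2}{4t}+o(1)\quad\text{uniformly on }B_{L\sqrt t}(p).
\end{equation}

On the other hand, integration by parts gives
$\frac d{ds}(\int d_p^2\,\nu_s)^{1/2}\leq\sqrt{I(s)}$. By Step~1 and
$I(s)\leq n/2s$, we have $\int_0^t\sqrt{I(s)}\,ds=(1+o(1))\sqrt{2kt}$.
Therefore
$$
 \int\frac{d_p^2}{4t}\,\nu_t\leq\frac k2+o(1)=\int z_t\,\nu_t+o(1).
$$
With \eqref{eq:zupper} and the tail bounds from \eqref{eq:gauss} and
\eqref{eq:zbounds}, this shows that $\int|z_t-d_p^2/4t|\,\nu_t\to0$. On
$B_{L\sqrt t}(p)$ the function $z_t-d_p^2/4t$ has gradient at most
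$CL/\sqrt t$, and balls of radius $\eta\sqrt t$ centered there have
$\nu_t$-measure at least $c(n,L,\eta)>0$. So the convergence is uniform
on $B_{L\sqrt t}(p)$, for every $L$. In view of \eqref{eq:zbounds}, for
$0<r_1<r<r_2$ and large $i$ we get
$$
 \{z_t\leq r_1^2/4\}\subset B_{r\sqrt{t_i}}(p)\subset\{z_t\leq r_2^2/4\}.
$$
Since $N(t_i')-N(t_i)\to0$, part (ii) follows from \eqref{eq:sublevel}.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) Call $R$ \emph{bad} if $\Vol B_R(p)>(1+\eps)v_k\omega_mR^k$. A bad
radius satisfies $R\geq c(n)>0$ by Bishop's inequality, and
$N(R^2)\geq-C$ by \eqref{eq:Svol}. If (i) fails, then for each $i$ there
is a pointed manifold $(M_i,p_i)$ satisfying \eqref{eq:hyp} that has $i$
bad radii in distinct dyadic intervals of $[1,\infty)$. Let $a_0$ and
$a_1$ be the squares of the least and the greatest of them.
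Proposition~\ref{prop:gaussian}(i) gives
$$
 \int_{a_0}^{a_1}D(a)\frac{da}a\leq C.
$$
For large $i$, the interval $[a_0,a_1]$ contains at least $ci/\log i$
disjoint intervals $[R^2/i,\,iR^2]$ with $R$ bad. So we can choose a bad
radius $R_i\geq\sqrt i$ for which the integral of $D\,da/a$ over this
interval tends to zero. Proposition~\ref{prop:gaussian}(ii) with
$t_i=R_i^2$ and Theorem~\ref{thm:entropy} give
$$
 \Vol B_{R_i}(p_i)=(1+o(1))e^{N(R_i^2)}v_kR_i^k
 \leq(1+o(1))v_k\omega_mR_i^k.
$$
This contradicts the choice of $R_i$. Hence (i) holds, and
\eqref{eq:sharp} follows.

(ii) Pass to a subsequence realizing the upper limit. This limit is
finite by (i), and we may assume that it is positive. Along a further
subsequence, the measures $R_i^{-k}\Vol$ converge to a measure $\mu$ on
$X$, and the limit in question is $\mu(B_1(o))$. Let $S^X$ be the entropy
of the heat kernel of $(X,d_X,\mu)$. If $x_i\to x\in X$ and $t>0$, then
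for large $i$ the pairs $(x_i,tR_i^2)$ are admissible with a constant
independent of $i$. By (L1) and Theorem~\ref{thm:entropy},
$$
 S_t^X(x)-\frac k2\log(4\pi et)
 =\lim_{i\to\infty}N_{tR_i^2}(x_i)\leq\log\omega_m.
$$
Write $\mu=\theta\,\cH^j|_{\mathcal R}$ as in (L4). For $x\in\mathcal R$,
(L1) applied to the rescalings at $x$ gives
$$
 \lim_{t\downarrow0}\Bigl(S_t^X(x)-\frac j2\log(4\pi et)\Bigr)
 =\log\theta(x).
$$
Comparing the two formulas shows that $j\geq k$. If $j>k$, then
$\cH^k(B_1(o))=\infty$ and there is nothing to prove. If $j=k$, then
$\theta\leq\omega_m$, so $\mu\leq\omega_m\cH^k$.

(iii) If $\Theta^k>0$, then by \eqref{eq:Svol} the function $N$ is
bounded below along a sequence tending to infinity. So
$\int_1^\infty D\,da/a<\infty$ by Proposition~\ref{prop:gaussian}(i).
Part (ii) of that proposition then applies to every sequence
$t_i\to\infty$, and (iii) follows.
\end{proof}

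\begin{proof}[Proof of Corollary~\ref{cor:scalar}]
For $k=n-2$ we have $\kappa=(1-\Scal/2)_+\leq1$. So $\kappa$ is
integrable, and \eqref{eq:sharp} applies with $\omega_2=4\pi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:biric}]
Hypothesis \eqref{eq:hyp} holds at every $p$, with $\Lambda$ depending on
$p$. By \eqref{eq:sharp}, $M$ has linear volume growth. If $M$ contains
a line, then $M=\Sigma\times\R$ with $\Sigma$ compact. In this case
$e(M)=2$, and both quantities in \eqref{eq:zhu} equal
$2\Vol\Sigma=\Theta^1\leq2\omega_{n-1}$.

Otherwise $e(M)=1$. Let $\beta$ be the Busemann function of a ray
$\gamma$ from $p$. By theorems of Sormani \cite{Sormani1,Sormani2} on
linear volume growth, $\beta$ is proper and bounded below, and
$\operatorname{diam}\beta^{-1}(r)=o(r)$. So every asymptotic cone is a
half-line based at its endpoint, and Theorem~\ref{thm:main}(ii) gives
$\Theta^1\leq\omega_{n-1}$.

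We finish with a radial comparison from infinity, in the spirit of
\cite{Sormani1,ZhouZhu,Zhu}. Fix $R>0$ and an integer $J$. Let $l_t$ be
the oscillation of $d(\gamma(t),\cdot)$ on $B_R(p)$, so that
$l_t\to l=\osc_{B_R(p)}\beta$. For $0\leq j<J$, slide
$B_R(p)\setminus\operatorname{Cut}(\gamma(t))$ a distance $jl_t$ along
the minimizing geodesics to $\gamma(t)$. The $J$ images are disjoint up
to null sets and lie in $B_{R+Jl_t}(p)$. By Bishop's comparison, each has
volume at least $(1-o(1))\Vol B_R(p)$ as $t\to\infty$. Thus
$J\Vol B_R(p)\leq\Vol B_{R+Jl}(p)$, and letting $J\to\infty$ gives
$$
 \Vol B_R(p)\leq l\cdot\liminf_{r\to\infty}\frac{\Vol B_r(p)}r.
$$
Now $l\leq2R$ gives the first inequality in \eqref{eq:zhu}, and
$l\leq R-\inf\beta$ shows that the limit exists.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:examples}]
For (b), take the product of $\R^{k-1}$ with the $(m+1)$-sphere of radius
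$\sqrt2$. In general, $\cC_{k+1}(W)$ equals $\Scal/2$ minus the sum of
the $\binom{m-1}2$ sectional curvatures of an orthonormal basis of
$W^\perp$. So here
$\cC_{k+1}\geq\frac12\binom{m+1}2-\frac12\binom{m-1}2=m-\frac12$. A ball
of radius $2\pi$ has volume at least $c(k)2^{m/2}\omega_{m+1}$, and
$2^{m/2}\omega_{m+1}/\omega_m\to\infty$ as $m\to\infty$.

For (a) and (c) we use metrics
$dr^2+\phi(r)^2g_{\Sph^{k-1}}+\psi(r)^2g_{\Sph^m}$ on
$\R^k\times\Sph^m$. The Ricci eigenvalues tangent to $\R^k$ are
\begin{equation}\label{eq:warped}
 -(k-1)\frac{\phi''}\phi-m\frac{\psi''}\psi,\qquad
 -\frac{\phi''}\phi+(k-2)\frac{1-\phi'^2}{\phi^2}
 -m\frac{\phi'\psi'}{\phi\psi}.
\end{equation}
The curvature tensor differs by $O(\eta)$ from that of the product of
$\R^k$ with a sphere of radius $\psi$, where
$$
 \eta=\frac{|\phi''|}\phi+\frac{|\psi''|}\psi+\frac{|1-\phi'^2|}{\phi^2}
 +\frac{|\phi'\psi'|}{\phi\psi}+\frac{\psi'^2}{\psi^2}.
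$$
Replacing $(\phi,\psi)$ by $(L\phi(r/L),\psi(r/L))$ multiplies
\eqref{eq:warped} and $\eta$ by $L^{-2}$. After this stretching, both
$\cC_{k+1}$ and the remaining Ricci eigenvalue are at least
\begin{equation}\label{eq:stretched}
 (m-1)\psi^{-2}-C(n)L^{-2}\eta.
\end{equation}

(a) Let $\phi$ be concave and increasing, equal to $r$ on $[0,1]$ and to
$2\sqrt r$ on $[5,\infty)$. Given $\psi_0>1$, let $\psi$ be nonincreasing,
equal to $\psi_0$ on $[0,5]$ and to $1/2$ for large $r$, with
$|\psi''|\leq\psi/(4mr^2)$. This is achieved by letting $\log\psi$ vary
slowly as a function of $\log r$. Then both numbers in \eqref{eq:warped}
are nonnegative and $\eta$ is bounded. By \eqref{eq:stretched}, the
curvature conditions hold for large $L$. If $p$ lies over the origin,
then $\Vol B_L(p)\geq v_k(L-\pi\psi_0)^k\omega_m\psi_0^m$, and $\psi_0$
is arbitrary.

(c) For large $r$ put $s=\log r$ and
$$
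 \xi=\sin^2(\log\log s)+\frac1s,\qquad\phi=re^{-m\xi},\qquad
 \psi=e^{-(k-1)(\xi+1/s)}.
$$
We have $d\xi/ds=o(s^{-1})$ and $d^2\xi/ds^2=o(s^{-2})$. After
multiplication by $r^2$, the two numbers in \eqref{eq:warped} become
$$
 \frac{m(k-1)}{s^2}+o(s^{-2}),\qquad(k-2)(e^{2m\xi}-1)+o(s^{-1}).
$$
Both are positive for large $r$, since $k\geq3$ and $\xi\geq1/s$. Also
$\eta=O(r^{-2})$ and $\psi^{-2}-1\geq1/s$.

To fill in this end, choose a large $r_0$ at which
$\sin^2(\log\log s)=1$. At $r_0$, both $\phi'$ and $\phi/r$ are close to
$e^{-m}$, and $r\psi'/\psi$ is close to zero. Attach there the cap
$$
 \phi=\rho\sin(x/\rho),\qquad\psi=c\,(1+\sigma x^2/\rho^2),\qquad
 0\leq x\leq\pi\rho/3,
$$
where $\sigma=\sigma(n)>0$ is small and $\rho,c$ are chosen to make
$\phi,\psi$ continuous. Both numbers in \eqref{eq:warped} are positive on
the cap. For $r_0$ large, $\phi'$ and $\psi'$ both jump downward at the
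junction. Mollify the two functions near it with the same kernel. Up to
arbitrarily small errors, $(\phi'',\psi'')$ becomes a convex combination
of its one-sided values plus nonpositive terms, and $\phi',\psi'$ stay
between their one-sided values. So the first number in \eqref{eq:warped}
stays positive. The second does too: near the junction
$(1-\phi'^2)/\phi^2\geq1/(2\rho^2)$, while the negative parts of its
other terms are small multiples of $\rho^{-2}$.

Now $\eta/(\psi^{-2}-1)$ is bounded and $\psi<1$ everywhere. By
\eqref{eq:stretched}, stretching gives $\Ric\geq0$ and
$\cC_{k+1}\geq m-1$ on the whole manifold. As $\xi$ varies slowly,
$$
 \frac{\Vol B_R(p)}{R^k}
 =v_k\omega_m\,e^{-2m(k-1)\sin^2(\log\log\log R)}+o(1),
$$
which proves (c).
\end{proof}

\appendix
\section{Heat kernels and limit spaces}\label{sec:appendix}

Let $M^n$ be complete with $\Ric\geq0$, and write $d=d(x,y)$. The
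estimates of Li and Yau \cite{LY}, with the derivative bounds of
\cite{Grigoryan}, give for $j=0,1,2$
\begin{equation}\label{eq:gauss}
 H_t(x,y)\geq\frac{e^{-d^2/3t}}{CV_t(x)},\qquad
 |\partial_t^jH_t|+\sqrt t\,|\nabla\partial_t^jH_t|
 \leq\frac{Ce^{-d^2/5t}}{t^jV_t(x)}.
\end{equation}
Kotschwar \cite{Kotschwar} proved
\begin{equation}\label{eq:loggrad}
 t|\nabla\log H_t|^2\leq C(1+d^2/t).
\end{equation}
Gradients may be taken in either variable. We also have
\begin{equation}\label{eq:Svol}
 |S_t-\log V_t|\leq C,\qquad0\leq\partial_tS_t\leq\frac n{2t},\qquad
 |\partial_t^2S_t|\leq\frac C{t^2}.
\end{equation}
The second bound is the integrated Li--Yau inequality. The other two
follow from \eqref{eq:gauss}, using for the last one that
$$
 \partial_t^2S_t(x)=-\int\partial_t^2H_t\,\log(V_t(x)H_t)\,dy
 -\int\frac{(\partial_tH_t)^2}{H_t}\,dy.
$$

The local Poincar\'e inequalities \cite[Theorem~4.7.2]{BGL} state that
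\begin{equation}\label{eq:poincare}
 2t|\nabla P_tf|^2\leq P_t(f^2)-(P_tf)^2\leq2tP_t|\nabla f|^2.
\end{equation}
The heat semigroup $\vec P_t$ of the Hodge Laplacian on one-forms, which
we identify with vector fields, is symmetric and satisfies \cite{Bakry}
\begin{equation}\label{eq:hodge}
 |\vec P_tZ|\leq P_t|Z|,\qquad\vec P_t\nabla f=\nabla P_tf.
\end{equation}
By a cutoff argument, the second relation holds whenever $f$ and
$\nabla f$ grow at most polynomially. If $|h|\leq1$, then
\eqref{eq:poincare} and \eqref{eq:hodge} bound
$$
 P_t(fh)-P_tf\,P_th
 =2\int_0^tP_{t-s}\langle\nabla P_sf,\nabla P_sh\rangle\,ds
$$
by $\sqrt{8t}\,P_t|\nabla f|$. By duality and truncation, every locally
Lipschitz $f$ with $P_t|f|(x)<\infty$ satisfies
\begin{equation}\label{eq:cheeger}
 P_t\bigl|f-P_tf(x)\bigr|(x)\leq\sqrt{8t}\,P_t|\nabla f|(x).
\end{equation}

Finally we list the facts about limits that were used. Convergence of
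spaces is pointed measured Gromov--Hausdorff convergence.

\begin{enumerate}[label=(L\arabic*)]
\item Pointed $\RCD(0,n)$ spaces whose unit balls at the base points have
measure bounded away from $0$ and $\infty$ subconverge to an $\RCD(0,n)$
space. Their heat kernels converge locally uniformly
\cite[Theorem~3.3]{AHT} and satisfy uniform two-sided Gaussian bounds
\cite{JLZ}, so the entropies converge. If locally uniformly Lipschitz
functions converge locally uniformly and their Laplacians are bounded in
$L^2_{\rm loc}$, then they converge strongly in $W^{1,2}_{\rm loc}$ and
their Laplacians converge weakly \cite[Theorem~4.4]{AH}.

\item If an $\RCD(0,n)$ space carries $k\leq n-1$ harmonic functions with
orthonormal gradients, then it is a metric measure product
$\R^k\times Y$, with these functions as the coordinates on $\R^k$ and
$Y$ an $\RCD(0,n-k)$ space; see \cite{Gigli} and \cite[Lemma~1.21]{ABS}.

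\item Suppose that an $\RCD(0,m)$ space $(Y,d,\mathfrak m)$ satisfies
$$
 \frac12\int\Delta\varphi\,|\nabla h|^2\geq\int\varphi
 \Bigl(\langle\nabla h,\nabla\Delta h\rangle+\frac{(\Delta h)^2}m
 +(m-1)|\nabla h|^2\Bigr)
$$
for all $h,\varphi\in D(\Delta)$ with $\Delta h\in W^{1,2}$,
$\varphi\geq0$, and $\varphi,\Delta\varphi\in L^\infty$. Then it is
$\RCD(m-1,m)$ \cite{EKS,CM}. In particular, by the Bishop--Gromov
inequality, $\mathfrak m(B_r(y))/\mathfrak m(Y)$ is at least the
corresponding ratio on $\Sph^m$.

\item If $(X,d,\mu)$ is a limit of $n$-manifolds with $\Ric\geq0$ and
rescaled volume measures, then there are an integer $j$ and a Borel set
$\mathcal R$ with $\mu=\theta\,\cH^j|_{\mathcal R}$ and
$0<\theta<\infty$, such that for $x\in\mathcal R$ the spaces
$(X,r^{-1}d,r^{-j}\mu,x)$ converge to $(\R^j,\theta(x)\mathcal L^j,0)$ as
$r\downarrow0$; see \cite{CN} and \cite[Theorem~4.1]{AHT}.
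\end{enumerate}

\begin{thebibliography}{99}

\bibitem{AH} L.~Ambrosio and S.~Honda, \emph{Local spectral convergence in
$\RCD^*(K,N)$ spaces}, Nonlinear Anal. \textbf{177} (2018).

\bibitem{AHT} L.~Ambrosio, S.~Honda, and D.~Tewodrose, \emph{Short-time
behavior of the heat kernel and Weyl's law on $\RCD^*(K,N)$ spaces},
Ann. Global Anal. Geom. \textbf{53} (2018).

\bibitem{Antonelli} G.~Antonelli, \emph{Universal volume growth bounds from
positive intermediate curvature}, arXiv:2608.14507.

\bibitem{ABS} G.~Antonelli, E.~Bru\`e, and D.~Semola, \emph{Volume bounds for
the quantitative singular strata of non collapsed RCD metric measure
spaces}, Anal. Geom. Metr. Spaces \textbf{7} (2019).

\bibitem{AX} G.~Antonelli and K.~Xu, \emph{New spectral Bishop--Gromov and
Bonnet--Myers theorems and applications to isoperimetry}, preprint (2024).

\bibitem{Bakry} D.~Bakry, \emph{\'Etude des transformations de Riesz dans les
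vari\'et\'es riemanniennes \`a courbure de Ricci minor\'ee}, S\'eminaire de
Probabilit\'es XXI, Springer, 1987.

\bibitem{BGL} D.~Bakry, I.~Gentil, and M.~Ledoux, \emph{Analysis and geometry
of Markov diffusion operators}, Springer, 2014.

\bibitem{Blachman} N.~Blachman, \emph{The convolution inequality for entropy
powers}, IEEE Trans. Inform. Theory \textbf{11} (1965).

\bibitem{BHJ} S.~Brendle, S.~Hirsch, and F.~Johne, \emph{A generalization of
Geroch's conjecture}, Comm. Pure Appl. Math. \textbf{77} (2024).

\bibitem{CM} F.~Cavalletti and E.~Milman, \emph{The globalization theorem for
the curvature-dimension condition}, Invent. Math. \textbf{226} (2021).

\bibitem{CC} J.~Cheeger and T.~Colding, \emph{Lower bounds on Ricci curvature
and the almost rigidity of warped products}, Ann. of Math. \textbf{144} (1996).

\bibitem{CN} T.~Colding and A.~Naber, \emph{Sharp H\"older continuity of
tangent cones for spaces with a lower Ricci curvature bound and
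applications}, Ann. of Math. \textbf{176} (2012).

\bibitem{EKS} M.~Erbar, K.~Kuwada, and K.-T.~Sturm, \emph{On the equivalence
of the entropic curvature-dimension condition and Bochner's inequality on
metric measure spaces}, Invent. Math. \textbf{201} (2015).

\bibitem{Ge} J.~Ge, \emph{Heat kernel geometry and Gromov's volume growth
conjecture}, arXiv:2608.13553.

\bibitem{Gigli} N.~Gigli, \emph{The splitting theorem in non-smooth context},
arXiv:1302.5555.

\bibitem{Grigoryan} A.~Grigor'yan, \emph{Upper bounds of derivatives of the
heat kernel on an arbitrary complete manifold}, J. Funct. Anal.
\textbf{127} (1995).

\bibitem{Gromov} M.~Gromov, \emph{Large Riemannian manifolds}, Lecture Notes
in Math. 1201, Springer, 1986.

\bibitem{JLZ} R.~Jiang, H.~Li, and H.~Zhang, \emph{Heat kernel bounds on
metric measure spaces and some applications}, Potential Anal.
\textbf{44} (2016).

\bibitem{Koirala} R.~Koirala, \emph{Volume growth under positive intermediate
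curvature and a Ricci lower bound}, arXiv:2608.17977.

\bibitem{KZ} B.~Kong and X.~Zhu, \emph{Positive scalar curvature and volume
growth}, arXiv:2608.14438.

\bibitem{Kotschwar} B.~Kotschwar, \emph{Hamilton's gradient estimate for the
heat kernel on complete manifolds}, Proc. Amer. Math. Soc. \textbf{135} (2007).

\bibitem{LY} P.~Li and S.-T.~Yau, \emph{On the parabolic kernel of the
Schr\"odinger operator}, Acta Math. \textbf{156} (1986).

\bibitem{MW} O.~Munteanu and J.~Wang, \emph{Geometry of three-dimensional
manifolds with scalar curvature lower bound}, preprint (2022).

\bibitem{Ni} L.~Ni, \emph{The entropy formula for linear heat equation},
J. Geom. Anal. \textbf{14} (2004).

\bibitem{Qin} L.~Qin, \emph{On Gromov's volume growth theorem},
arXiv:2611.27878.

\bibitem{Sormani1} C.~Sormani, \emph{Busemann functions on manifolds with
lower bounds on Ricci curvature and minimal volume growth},
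J. Differential Geom. \textbf{48} (1998).

\bibitem{Sormani2} C.~Sormani, \emph{The almost rigidity of manifolds with
lower bounds on Ricci curvature and minimal volume growth},
Comm. Anal. Geom. \textbf{8} (2000).

\bibitem{Stam} A.~Stam, \emph{Some inequalities satisfied by the quantities of
information of Fisher and Shannon}, Information and Control \textbf{2} (1959).

\bibitem{WXZZ} J.~Wang, Z.~Xie, B.~Zhu, and X.~Zhu, \emph{Positive scalar
curvature meets Ricci limit spaces}, arXiv:2212.10416.

\bibitem{WXZ} G.~Wei, G.~Xu, and S.~Zhang, \emph{Volume growth and positive
scalar curvature}, preprint (2024).

\bibitem{ZhouZhu} J.~Zhou and J.~Zhu, \emph{Optimal volume bound and volume
growth for Ricci-nonnegative manifolds with positive bi-Ricci curvature},
J. Reine Angew. Math. (2025).

\bibitem{ZZ} B.~Zhu and X.~Zhu, \emph{Optimal diameter estimates of
three-dimensional Ricci limit spaces}, arXiv:2302.09415.

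\bibitem{Zhu} J.~Zhu, \emph{Sharp volume estimates under positive bi-Ricci
curvature in all dimensions}, arXiv:2611.35643.

\end{thebibliography}

\end{document}
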